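\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Til{\mathcal{T}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\wt{\operatorname{wt}}
\def\wind{\operatorname{wind}}
\def\loss{\operatorname{loss}}

\begin{document}

\title{Critical self-avoiding walks on rhombus--triangle tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 82B41. Secondary: 60K35, 82B23, 52C20.}
\keywords{Self-avoiding walk, connective constant, Yang--Baxter weights, rhombic tiling, square--triangle tiling, parafermionic observable}

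\begin{abstract}
We study the self-avoiding walk with Nienhuis' Yang--Baxter weights. We show that it is critical on every tiling of the plane by unit rhombi and equilateral triangles for which the weights are nonnegative. No periodicity is assumed. More precisely, the total weight of the $n$-step walks from any starting edge lies between $4/5$ and $\exp(O(\sqrt n\log n))$, uniformly over all such tilings. For rhombic tilings and for square--triangle tilings, the upper bound improves to $\exp(O(\sqrt n))$.
\end{abstract}

\maketitle

\section*{Introduction}
The \emph{connective constant} of a lattice is the exponential growth rate of its number of self-avoiding walks. For the honeycomb lattice it equals $\sqrt{2+\sqrt2}$, as predicted by Nienhuis~\cite{Nie82} and proved by Duminil-Copin and Smirnov~\cite{DS12}. This model belongs to a family of weighted walks on rhombi, found in~\cite{Nie90} by solving the Yang--Baxter equation and recovered in~\cite{IC09} from discrete holomorphicity. The weight of a rhombus depends only on its angle, so the model makes sense on any rhombic tiling. Local weights of this kind are expected to be critical regardless of how the rhombi are arranged. This has been confirmed on wide classes of tilings for the Ising model~\cite{CS12}, percolation~\cite{GrM14}, and the random-cluster model~\cite{DLM18}.

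Much less is known for the self-avoiding walk. Glazman~\cite{Gla15} proved criticality for the lattice of translates of one rhombus. Glazman and Manolescu~\cite{GM20} began the study of universality by treating half-planes tiled by columns, where each column consists of translates of one rhombus. These works, like~\cite{DS12}, rely on a family of parallel translation-invariant strips. To our knowledge, criticality on a general tiling has remained open.

In this paper we prove criticality on all rhombic tilings with nonnegative weights. We also allow equilateral triangles as tiles. The result therefore applies to every square--triangle tiling, including the aperiodic ones which model dodecagonal quasicrystals.

Both halves of the proof use the parafermionic observable. For the lower bound, we apply it in the complement of a slit, as was done for the random-cluster model in~\cite{DC12}. The slit must be nearly straight, and a general tiling need not have a suitable path of edges. We let the slit run along diagonals of rhombi, and find weights for the resulting half-rhombi which restore the required signs. For the upper bound, we replace the Hammersley--Welsh decomposition~\cite{HW62} with a cut along a bounded number of train tracks which the walk rarely visits.

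On the honeycomb lattice itself, finer results are available. The Hammersley--Welsh bound was improved in~\cite{DGHM20}, and the diameter exponent $3/4$ is the subject of the recent preprint~\cite{OAI26}. We do not address the universality of critical exponents here.

\section{Main results}\label{sec:main}
We first define the model and then state our bounds.

An \emph{admissible tiling} $\Til$ is an edge-to-edge tiling of the plane by equilateral triangles and rhombi of side $1$, in which all angles of the rhombi belong to $[\pi/3,2\pi/3]$. A \emph{dart} is an edge together with one of its two unit normals. Its \emph{direction} is the argument of this normal, which points from the \emph{tail} tile to the \emph{head} tile.

A \emph{walk} of length $|\gamma|=n$ is a sequence $\gamma=(a_0,\dots,a_n)$ of darts with distinct edges such that the head of $a_{j-1}$ is the tail of $a_j$ for each $j$. Its $j$-th \emph{step} is the segment joining the midpoints of $a_{j-1}$ and $a_j$. We require the steps to form a simple curve. A step either goes around a corner of a tile or goes \emph{straight} across a rhombus. A tile contains at most two steps. If it contains two, it is a rhombus and the steps go around opposite corners.

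For $\theta\in[\pi/3,2\pi/3]$, put $A:=\frac38\theta$, $B:=\frac38(\pi-\theta)$, and $D:=\sin(\frac\pi4+A)\sin(\frac\pi4+B)$. Nienhuis' weights are
\begin{equation}\label{eq:weights}
u(\theta):=\frac{\sin\frac\pi4\,\sin B}{D},\qquad
v(\theta):=\frac{\sin A\,\sin B}{D},\qquad
w(\theta):=\frac{\sin(\frac\pi4-A)\,\sin B}{D}.
\end{equation}
Note that $v(\theta)=v(\pi-\theta)$. The \emph{weight} $\wt(\gamma)$ is the product of the following factors over the tiles containing a step of $\gamma$:
\begin{itemize}
\item $\kappa:=1/(2\cos\frac\pi8)=1/\sqrt{2+\sqrt2}$ for a triangle;
\item $u(\theta)$ for a rhombus with one step, going around a corner of angle $\theta$;
\item $v(\theta)$ for a rhombus with angles $\theta,\pi-\theta$ and a straight step;
\item $w(\theta)$ for a rhombus with two steps, going around the corners of angle $\theta$.
\end{itemize}
These are the weights used in~\cite{Gla15,GM20}. For a dart $a$, let $c_n(a)$ be the total weight of the walks of length $n$ with $a_0=a$.

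\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every admissible tiling, every dart $a$, and every $n\geq1$,
\begin{equation*}
\tfrac45\leq c_n(a)\leq \exp\left(C\sqrt n\,\log(n+1)\right).
\end{equation*}
\end{theorem}

\begin{corollary}[Criticality]\label{cor:crit}
For every admissible tiling and every dart $a$, we have $c_n(a)^{1/n}\to1$. For $x>0$, the susceptibility $\sum_{n}c_n(a)x^n$ is finite if and only if $x<1$.
\end{corollary}

\begin{example}
For the tiling by triangles, $c_n(a)$ is $\kappa^n$ times a number of self-avoiding walks on the honeycomb lattice, and we recover the theorem of~\cite{DS12}. Next, consider a copy of $\Z^2$ whose horizontal edges in column $j$ have argument $\alpha_j$ and whose vertical edges in row $k$ have argument $\beta_k$, where $\beta_k-\alpha_j\in[\pi/3,2\pi/3]$ for all $j,k$. Both sequences are constant in~\cite{Gla15}, and one of them is constant in~\cite{GM20}. Corollary~\ref{cor:crit} allows both to vary. It also applies to tilings which are not grids, such as five sectors of rhombi of angle $2\pi/5$ arranged around a point.
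\end{example}

\begin{example}
On a tiling by squares and triangles, the weights are
\begin{equation*}
\kappa\approx0.5412,\qquad u\approx0.4084,\qquad v\approx0.3209,\qquad w\approx0.1127.
\end{equation*}
These four numbers are critical for every such tiling, whatever the proportion and the arrangement of the squares.
\end{example}

In all of these examples the logarithm can be removed, and we obtain a bound of the same form as in~\cite{HW62}.

\begin{theorem}\label{thm:nolog}
If an admissible tiling has no triangles, then $c_n(a)\leq\exp(C\sqrt n)$ for all $a$ and $n$, with an absolute constant $C$. The same bound holds for any admissible tiling with finitely many tile shapes, with $C$ depending only on the shapes.
\end{theorem}

\begin{remark}
The critical value $x=1$ is unchanged if the steps are assigned any lengths lying between two positive constants, as in~\cite{GM20}. The restriction on the angles is inherent in the model, since $w(\theta)<0$ for $2\pi/3<\theta<\pi$. In particular, our results say nothing about the signed model on Penrose tilings.
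\end{remark}

\section{Background on the parafermionic observable}
We recall the local relations of~\cite{IC09,DS12,Gla15}, with proofs. We then adapt them to domains whose boundary may contain diagonals of rhombi. Throughout, we write
\begin{equation*}
\phi(s):=e^{3is/8}.
\end{equation*}

\subsection{Weights}
\begin{lemma}[cf.~\cite{Gla15}]\label{lem:weights}
For $\theta\in[\pi/3,2\pi/3]$, we have $0<u(\theta),v(\theta)\leq1$ and $0\leq w(\theta)\leq u(\theta)^2$. Moreover,
\begin{align}
1&=u(\theta)\phi(\theta)+v(\theta)+u(\pi-\theta)\phi(\theta-\pi),\label{eq:first}\\
w(\theta)&=u(\theta)\phi(\mp\theta)+v(\theta)\phi(\pm2\pi).\label{eq:second}
\end{align}
\end{lemma}
\begin{proof}
We have $A,B\in[\frac\pi8,\frac\pi4]$ and $A+B=\frac{3\pi}8$. The inequalities follow from~\eqref{eq:weights} and
\begin{equation*}
2D^2\left(u(\theta)^2-w(\theta)\right)=\sin B\,\cos(B+\tfrac\pi4)\cos(2B-\tfrac\pi4).
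\end{equation*}
The imaginary part of~\eqref{eq:first} is immediate, and its real part is the identity $D=\sin\frac\pi4\sin\frac{3\pi}8+\sin A\sin B$. After multiplication by $D/\sin B$, equation~\eqref{eq:second} becomes
\begin{equation*}
\sin(\tfrac\pi4-A)=e^{\mp iA}\sin\tfrac\pi4+e^{\pm3\pi i/4}\sin A.\qedhere
\end{equation*}
\end{proof}

Since $w\leq u^2$, cutting a walk $\gamma$ into consecutive walks $\gamma_1,\dots,\gamma_k$ gives
\begin{equation}\label{eq:submult}
\wt(\gamma)\leq\wt(\gamma_1)\cdots\wt(\gamma_k).
\end{equation}

\subsection{Winding}
A step around a corner of angle $\theta$ turns the dart by $\pm\theta$, with left turns counted positively. A straight step turns it by $0$. The \emph{winding} $\wind(\gamma)$ is the sum of these angles. Each step makes an angle of at most $\pi/3$ with its two darts. Thus $\wind(\gamma)$ is the total turning of the polygonal curve $\gamma$, measured from its first dart to its last dart.

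We use two forms of Hopf's Umlaufsatz.
\begin{enumerate}
\item[(U1)] A simple closed polygonal curve has total turning $2\pi$ if it is oriented counterclockwise, and $-2\pi$ otherwise.
\item[(U2)] A simple polygonal curve which begins and ends with a ray has total turning in $[-\pi,\pi]$.
\end{enumerate}
The second form follows from the first by closing the curve along a large circle.

\subsection{A conservation law}
\begin{definition}
A \emph{barrier} for a dart $a$ is a union $\Gamma$ of edges and of diagonals of rhombi, with at most one diagonal in each rhombus, such that the edge of $a$ lies in an unbounded connected component of $\Gamma$. A \emph{$\Gamma$-walk} is a walk starting with $a$ which meets $\Gamma$ only at its endpoints. Here we also allow the last dart to equal $a$. A $\Gamma$-walk is \emph{stopped} if it has positive length and ends on $\Gamma$, and is \emph{free} otherwise.
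\end{definition}

A rhombus with a diagonal in $\Gamma$ is called \emph{cut}. Each of its two halves has one corner off the diagonal, called its \emph{apex}. A step of a $\Gamma$-walk in a cut rhombus must go around an apex. If the apex has angle $\psi$, we give this step the weight
\begin{equation*}
y(\psi):=w(\psi)/u(\psi),
\end{equation*}
whether or not the other half is visited. Keeping the usual weights on all other tiles, we obtain a modified weight $\wt_\Gamma$. Lemma~\ref{lem:weights} gives $y\leq u$ and $y^2\leq yu=w$, and therefore
\begin{equation}\label{eq:dominated}
0\leq\wt_\Gamma(\gamma)\leq\wt(\gamma).
\end{equation}
Set $z(\gamma):=\wt_\Gamma(\gamma)\,\phi(\wind(\gamma))$.

Suppose that the last dart of a free walk $\gamma$ enters a half of a cut rhombus. This half has not been visited, because a step in it uses both of its sides. So $\gamma$ has a unique extension $\gamma^+$ by one step, and this step turns by $\pm\psi$. We define $\loss(\gamma):=z(\gamma)-z(\gamma^+)$. By~\eqref{eq:second} and $\phi(8\pi/3)=-1$,
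\begin{equation}\label{eq:loss}
\loss(\gamma)=z(\gamma)\bigl(1-y(\psi)\phi(\pm\psi)\bigr)
=z(\gamma)\,\frac{v(\psi)}{u(\psi)}\,\phi\bigl(\pm(\psi-\tfrac{2\pi}3)\bigr).
\end{equation}
For all other free walks, we set $\loss(\gamma):=0$.

The next identity keeps track of the length of the walks. On the honeycomb lattice, this corresponds to the off-critical identity of~\cite{EGGL12}.

\begin{proposition}\label{prop:conserve}
For every barrier $\Gamma$ and every $n\geq0$,
\begin{equation}\label{eq:conserve}
1=\sum_{\substack{\gamma\text{ stopped}\\ |\gamma|\leq n}}z(\gamma)
+\sum_{\substack{\gamma\text{ free}\\ |\gamma|<n}}\loss(\gamma)
+\sum_{\substack{\gamma\text{ free}\\ |\gamma|=n}}z(\gamma).
\end{equation}
\end{proposition}
\begin{proof}
Fix $m\geq0$ and an uncut tile $T$. Call a $\Gamma$-walk \emph{incoming} if it is free of length $m$ and its last dart enters $T$. Call it \emph{outgoing} if it has length $m+1$ and its last step lies in $T$. We show that the sums of $z$ over incoming and over outgoing walks agree. Then~\eqref{eq:conserve} follows by summing over all tiles and all $m<n$.

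We group these walks by their unoriented steps outside $T$. Those steps form an initial segment, which enters $T$ through some side $e$, and at most one \emph{excursion}, which joins two other sides of $T$. Within a group, we factor out the weights of the other tiles and the winding of the initial segment. For a side $p\neq e$, let $\omega_p$ be the turn of the step from $e$ to $p$. These turns are $\pm\pi/3$ in a triangle, and $\theta,0,\theta-\pi$ in a rhombus. If there is no excursion, the required identity is $1=2\kappa\cos\frac\pi8$ or~\eqref{eq:first}.

Now suppose that the walk leaves $T$ through $p$ and returns through $q$. We claim that its winding from $e$ up to the return equals
\begin{equation}\label{eq:return}
\omega_q-\pi\quad\text{if }\omega_q<\omega_p,\qquad\qquad \omega_q+\pi\quad\text{if }\omega_q>\omega_p.
\end{equation}
By symmetry, assume $\omega_q<\omega_p$. Close the excursion by the step from $q$ to $p$. This step turns by $\omega_p-\omega_q-\pi$ and has $e$ on its left. The resulting simple closed curve avoids both $\Gamma$ and the initial segment, which together connect $e$ to infinity. So the curve is oriented clockwise. By (U1), the excursion has winding $\omega_q-\omega_p-\pi$, which gives~\eqref{eq:return}.

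A group with an excursion contains two incoming walks, one for each orientation of the excursion. In a triangle, it contains no outgoing walks, and indeed $\phi(-4\pi/3)+\phi(4\pi/3)=0$. In a rhombus, an incoming walk extends to the fourth side unless its step in $T$ is straight. Write $u_1,w_1$ for the values of $u,w$ at $\theta$, and $u_2,w_2$ for their values at $\pi-\theta$. The three choices of $\{p,q\}$ require
\begin{align*}
u_1\phi(-\pi)+v\,\phi(\theta+\pi)&=w_1\phi(\theta-\pi),\\
u_2\phi(\pi)+v\,\phi(\theta-2\pi)&=w_2\phi(\theta),\\
u_1\phi(\theta-2\pi)+u_2\phi(\theta+\pi)&=w_1\phi(-2\pi)+w_2\phi(2\pi).
\end{align*}
The first two equations are instances of~\eqref{eq:second}. For the third, substitute $w_1=u_1\phi(\theta)+v\phi(-2\pi)$ and $w_2=u_2\phi(\theta-\pi)+v\phi(2\pi)$, and use $\phi(-4\pi)+\phi(4\pi)=0$.
\end{proof}

\section{Cutting a slit}
This section establishes the lower bound in Theorem~\ref{thm:main}, in the following form.

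\begin{theorem}\label{thm:lower}
For every admissible tiling, every dart $a$, and every $n$, we have $c_n(a)\geq\cos\frac{3\pi}{16}>\frac45$.
\end{theorem}

Rotate the plane so that $a$ points up. Let $o_0$ and $o_1$ be the left and right endpoints of its edge. We define vertices $o_2,o_3,\dots$ inductively. If some edge leaves $o_j$ with argument in $[-\pi/6,\pi/6]$, let $o_{j+1}$ be its other endpoint. Otherwise, this interval of arguments lies strictly inside a corner at $o_j$. The corner has angle $\theta>\pi/3$, so it belongs to a rhombus, and we let $o_{j+1}$ be the opposite vertex of that rhombus.

In the second case, the sides leaving $o_j$ have arguments $\delta_-<-\pi/6$ and $\delta_+>\pi/6$ with $\delta_+-\delta_-=\theta\leq2\pi/3$. Hence
\begin{equation}\label{eq:deltas}
-\tfrac\pi2<\delta_-<-\tfrac\pi6,\qquad \tfrac\pi6<\delta_+<\tfrac\pi2.
\end{equation}
In particular, the diagonal $o_jo_{j+1}$ has argument in $(-\pi/6,\pi/6)$, and the rhombus lies in the vertical strip over this diagonal.

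The path $\Gamma:=o_0o_1o_2\cdots$ is therefore the graph of a function on a half-line, and it is a barrier for $a$. We orient the edges of $\Gamma$ and the sides of the cut rhombi from left to right.

\begin{lemma}\label{lem:slit}
Let $\gamma$ be a $\Gamma$-walk which is stopped or whose last dart enters a cut rhombus. Let $\delta\in(-\pi/2,\pi/2)$ be the argument of its last edge. Then $\wind(\gamma)-\frac\pi2=\delta\pm\frac{3\pi}2$ for some choice of sign.
\end{lemma}
\begin{proof}
If $\gamma$ is not stopped, extend it vertically through the unvisited half-rhombus until it reaches $\Gamma$. Let $q\in\Gamma$ be the endpoint. Return from $q$ to the midpoint of $a$ by following $\Gamma$ to the left. This produces a simple closed curve. The part of $\Gamma$ to the right of $q$ is unbounded, so it lies outside this curve.

If the curve reaches $q$ from above, it is thus oriented clockwise. The added part turns by $-\pi-\delta$ between the last dart and $a$, so $\wind(\gamma)=\delta-\pi$ by (U1). If the curve reaches $q$ from below, it is oriented counterclockwise. The added part turns by $-\delta$, so $\wind(\gamma)=\delta+2\pi$. This includes the case where the last dart is $a$, in which $\delta=0$ and nothing is added.
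\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Multiply~\eqref{eq:conserve} by $\phi(-\pi/2)$ and take real parts. The left-hand side becomes $\cos\frac{3\pi}{16}$. The last sum contributes at most $c_n(a)$ by~\eqref{eq:dominated}. It remains to check that all other terms are nonpositive. For this we use
\begin{equation}\label{eq:negative}
\operatorname{Re}\phi(\delta\pm\tfrac{3\pi}2)\leq0\qquad\text{for }|\delta|\leq\tfrac\pi6.
\end{equation}
For a stopped walk, Lemma~\ref{lem:slit} and~\eqref{eq:negative} apply directly.

Suppose that a free walk $\gamma$ enters a cut rhombus, whose apex angle is $\psi=\pi-\theta$. In either half, the step following a side of argument $\delta_+$ turns left, and the step following a side of argument $\delta_-$ turns right. By~\eqref{eq:loss} and Lemma~\ref{lem:slit}, $\phi(-\pi/2)\loss(\gamma)$ is a nonnegative multiple of $\phi(\delta'\pm\frac{3\pi}2)$, where, respectively,
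\begin{equation*}
\delta'=\delta_+-(\theta-\tfrac\pi3)=\delta_-+\tfrac\pi3
\qquad\text{or}\qquad
\delta'=\delta_-+(\theta-\tfrac\pi3)=\delta_+-\tfrac\pi3.
\end{equation*}
By~\eqref{eq:deltas}, we have $|\delta'|<\pi/6$ in both cases, and~\eqref{eq:negative} applies again.
\end{proof}

\section{Tracks and half-planes}\label{sec:tracks}
We now turn to the upper bound. In this section we bound the total weight of the walks whose two ends lie on the boundaries of discrete half-planes containing them.

\subsection{Tracks}
The following definition extends the train tracks of a rhombic tiling~\cite{KS05}.

\begin{definition}
A \emph{track} is a bi-infinite sequence of darts, joined by consecutive steps, which goes straight across each rhombus and turns alternately left and right in the triangles that it meets. If it meets no triangles, its darts have a common direction $d$. Otherwise, they have two directions $d\pm\pi/6$. In both cases, we call $d$ the \emph{direction} of the track.
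\end{definition}

Every straight step and every step in a triangle extends to a track. A dart lies on at most two tracks, so a tile lies on at most eight.

Every step of a track $t$ makes an angle of at most $\pi/3$ with $d$. Thus, in coordinates where $d=0$, the steps form the graph of a function on $\R$. It follows that the tiles of $t$ are distinct, since two straight steps in one rhombus would cross. We also write $t$ for the set of these tiles.

The left endpoints of the darts of $t$ trace a path of edges, called the \emph{left rail}. The \emph{right rail} is defined similarly. Each edge of a rail is parallel to the step of $t$ in the adjacent tile. So the rails are also graphs of functions on $\R$, lying above and below the steps of $t$. The union of the tiles of $t$ has its boundary on the rails, and therefore fills the region between them.

The set $H(t)$ of tiles above the left rail is called a \emph{half-plane}. The tiles below the right rail form the half-plane of the reversed track. A dart which enters or leaves $H(t)$ lies on the left rail, and its other tile belongs to $t$.

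For every dart $b$, we fix a track $s(b)$ such that
\begin{equation}\label{eq:sb}
\text{$b$ leaves $H(s(b))$.}
\end{equation}
To construct it, take the step in the head of $b$ which is parallel to the edge of $b$ and has that edge on its left, and extend this step to a track.

\begin{definition}
Let $0<\eta\leq\pi/6$. A tiling is \emph{$\eta$-regular} if every step of every track makes an angle of at most $\alpha:=\pi/3-\eta$ with the direction of that track.
\end{definition}

\begin{remark}\label{rmk:regular}
A straight step makes an angle of $|\theta-\pi/2|$ with its darts, and a step of a track in a triangle has direction exactly $d$. Hence an admissible tiling without triangles is $\pi/6$-regular. An admissible tiling whose rhombi have all angles in $[\pi/3+\eta,2\pi/3-\eta]$ is $\eta$-regular.
\end{remark}

For the rest of this section, we assume that the tiling is $\eta$-regular.

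\begin{lemma}\label{lem:cross}
Let $t,t'$ be tracks with directions $d,d'$. If a dart of $t'$ enters $H(t)$, then $\sin(d'-d)>0$. If a dart of $t'$ leaves $H(t)$, then $\sin(d'-d)<0$. In particular, at most one dart of $t'$ enters or leaves $H(t)$.
\end{lemma}
\begin{proof}
The direction of a dart entering $H(t)$ is within $\alpha$ of $d+\pi/2$. If the dart belongs to $t'$, then its direction is also within $\pi/6$ of $d'$. The first claim follows since $\alpha+\pi/6<\pi/2$, and the second is symmetric. Entries and exits alternate along $t'$, which gives the last claim.
\end{proof}

\begin{lemma}\label{lem:hull}
Let $S$ be a nonempty finite set of tiles. The intersection $\Omega$ of all half-planes containing $S$ is finite.
\end{lemma}
\begin{proof}
Choose a disk containing the tiles of $S$. If the tiles of a track avoid this disk, then $S$ lies on one side of the track, so the track is disjoint from $\Omega$. Thus only finitely many tracks meet $\Omega$. Given $T\in\Omega$, choose a track $t$ through $T$, and let $b$ be its dart with head $T$. Both $t$ and $s(b)$ contain $T$. By~\eqref{eq:sb} and Lemma~\ref{lem:cross}, the pair $(t,s(b))$ determines $b$, and hence $T$.
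\end{proof}

\subsection{Exposed walks}
Given half-planes $H$ and $H'$, we say that a walk of positive length is \emph{$(H,H')$-exposed} if all of its steps lie in $H\cap H'$, its first dart enters $H$, and its last dart leaves $H'$.

\begin{proposition}\label{prop:exposed}
For any half-planes $H,H'$, the $(H,H')$-exposed walks with a given first dart have total weight at most $M:=1/\sin(3\eta/8)$.
\end{proposition}

The proof rests on a bound for the winding. Let $H=H(t)$, where $t$ has direction $d$. Write the direction of the given first dart $a$ as $d+\pi/2+\omega_0$, with $|\omega_0|\leq\alpha$.

\begin{lemma}\label{lem:wind}
For any half-plane $H'$, every $(H,H')$-exposed walk $\gamma$ starting with $a$ satisfies $|\omega_0+\wind(\gamma)|\leq\pi+\alpha$.
\end{lemma}
\begin{proof}
If the last dart leaves $H$, replace $H'$ with $H$. Let $H'=H(t')$, where $t'$ has direction $d'$. Let $p\neq q$ be the initial and final points of $\gamma$. Consider the ray $R$ from $p$ with direction $d-\pi/2$ and the ray $R'$ from $q$ with direction $d'-\pi/2$. Apart from their origins, they lie strictly below the left rails of $t$ and $t'$, respectively. Hence each of them meets $\gamma$ only at its origin.

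We claim that $R\cap R'=\emptyset$. If $t'=t$, this holds because the rail is a graph. Otherwise, the head $T'$ of the last dart lies in $t'\cap H$. Suppose that $o\in R\cap R'$. Neither ray contains the origin of the other, so $o\neq p,q$ and the rays are not parallel.

The point $p$ lies on or above the left rail of $t'$, while $o$ lies strictly below it. So the segment $[p,o]$ meets this rail at a point $r\neq o$. Let $T''\in t'$ be a tile whose edge on this rail contains $r$. Then $T''\notin H$. Indeed, if $r\neq p$, then $r$ is strictly below the left rail of $t$. If $r=p$, then $T''$ is the tail of $a$, because the head of $a$ lies in $H'$.

Let $\xi$ be the linear coordinate in the direction $d'$. Then
\begin{equation*}
\xi(q)-\xi(r)=\xi(o)-\xi(r)=|o-r|\sin(d-d')\neq0.
\end{equation*}
If $\sin(d-d')>0$, then $T''$ precedes $T'$ along $t'$, so $t'$ enters $H$. If $\sin(d-d')<0$, then $T'$ precedes $T''$, so $t'$ leaves $H$. Both cases contradict Lemma~\ref{lem:cross}, and the claim follows.

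Thus $R$, $\gamma$, and $R'$ form a simple curve. Its total turning is $\omega_0+\wind(\gamma)+\omega_1$, where $\omega_1\in[-\alpha,\alpha]$ is the angle from the last dart to $R'$. Now apply (U2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exposed}]
It suffices to consider a nonempty finite family of such walks. Let $S$ be the set of tiles containing their steps, and let $\Omega\subseteq H\cap H'$ be given by Lemma~\ref{lem:hull}. Let $\Gamma$ be the union of the edges of all tiles outside $\Omega$. It contains the left rail of $t$, so it is a barrier for $a$, with no cut rhombi. Every walk in our family is a stopped $\Gamma$-walk. Since $\Omega$ is finite, Proposition~\ref{prop:conserve} with $n$ large gives
\begin{equation*}
\sum_{\gamma\text{ stopped}}\wt(\gamma)\cos\left(\tfrac38(\omega_0+\wind(\gamma))\right)=\cos(\tfrac38\omega_0)\leq1.
\end{equation*}
The last dart of any stopped walk leaves $\Omega$, so it leaves some half-plane $H''\supseteq\Omega$. The walk is then $(H,H'')$-exposed. By Lemma~\ref{lem:wind}, each cosine in the sum is at least $\cos(\frac38(\pi+\alpha))=\sin(3\eta/8)$.
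\end{proof}

\section{Counting all walks}
We first bound $c_n(a)$ on regular tilings. We then reduce the general case to this one by changing the directions of the edges.

\subsection{From exposed walks to arbitrary walks}
\begin{theorem}\label{thm:regular}
There is an absolute constant $C$ such that on every $\eta$-regular admissible tiling, $c_n(a)\leq\exp(C\sqrt n\log(1/\eta))$ for all $a$ and $n$.
\end{theorem}

Fix $n\geq1$ and put $m:=\lceil\sqrt n\rceil$. For each tile $T$, fix a track $t$ through $T$, and list its tiles as $(T_j)_{j\in\Z}$ with $T_0=T$. For $1\leq k\leq m$, let $s_k:=s(b)$, where $b$ is the dart from $T_{k-1}$ to $T_k$. Similarly, let $s_{-k}:=s(b)$, where $b$ is the dart from $T_{-k+1}$ to $T_{-k}$. By~\eqref{eq:sb} and Lemma~\ref{lem:cross},
\begin{equation}\label{eq:cutoff}
T_j\in H(s_k)\iff j<k,\qquad\qquad T_j\in H(s_{-k})\iff j>-k.
\end{equation}

\begin{definition}
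A \emph{fence} of $T$ is a set of tiles of the form
\begin{equation*}
F=s_{-l}\cup\{T_j\mid -l<j<k\}\cup s_k,\qquad 1\leq k,l\leq m.
\end{equation*}
The \emph{half-planes of $F$} are the six half-planes of $t$, $s_k$, $s_{-l}$, and their reversals.
\end{definition}

Thus a fence is shaped like the letter H, with $T$ on the crossbar.

\begin{lemma}\label{lem:few}
For every walk $\gamma$ of length $n$ and every tile $T$, some fence of $T$ contains at most $22\sqrt n$ steps of $\gamma$.
\end{lemma}
\begin{proof}
The tracks $s_1,\dots,s_m$ are distinct by~\eqref{eq:cutoff}, and each tile lies on at most eight tracks. So one of them contains at most $8n/m\leq8\sqrt n$ steps. The same holds for $s_{-1},\dots,s_{-m}$. The crossbar has at most $2m-1$ tiles, and so contains at most $4m-2\leq6\sqrt n$ steps.
\end{proof}

\begin{lemma}\label{lem:fence}
Let $\gamma$ be a walk of positive length with no steps in a fence $F$. If the tail of its first dart lies in $F$, then this dart enters a half-plane of $F$ containing all steps of $\gamma$.
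\end{lemma}
\begin{proof}
A walk with no steps in a track stays on one side of it. This proves the claim when the tail lies in $s_k$ or $s_{-l}$. Otherwise, the tail lies on the crossbar, and hence in $H(s_k)\cap H(s_{-l})$. The walk avoids $s_k$ and $s_{-l}$, so it stays in this intersection. By~\eqref{eq:cutoff}, the intersection meets $t$ only in the crossbar. Thus $\gamma$ has no steps in $t$, and stays on one side of $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Let $\gamma$ be a walk of length $n$ starting with $a$. Apply Lemma~\ref{lem:few} to the tiles of its first and last steps, obtaining fences $F$ and $F'$. There are $O(n^2)$ possibilities for the last tile and $m^2$ fences of each tile. So there are $O(n^4)$ possibilities for $(F,F')$. We fix one of them, together with the number $N\leq44\sqrt n$ of steps of $\gamma$ in $F\cup F'$.

These $N$ steps include the first and the last one. They are separated by $N-1$ \emph{pieces}, which are walks, possibly of length zero, with no steps in $F\cup F'$. Apply Lemma~\ref{lem:fence} to a piece of positive length and to its reversal. We see that the piece is $(H,H')$-exposed, where $H$ and $H'$ are among the twelve half-planes of $F$ and $F'$. A piece has length zero exactly when the head of its first dart lies in $F\cup F'$. By Proposition~\ref{prop:exposed}, the possible pieces with a given first dart therefore have total weight at most $144M$. The single steps with a given first dart have total weight at most $3$.

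Using~\eqref{eq:submult} and summing over the steps and the pieces in order, we find
\begin{equation*}
c_n(a)\leq O(n^4)\sum_{N\leq44\sqrt n}(432M)^N.
\end{equation*}
The result follows since $M=O(1/\eta)$ and $\eta\leq\pi/6<1$.
\end{proof}

\subsection{Colliding directions}
Call a rhombus \emph{degenerate} if it has an angle of $\pi/3$. As observed in~\cite{Gla15}, such a rhombus behaves like two triangles. Indeed,~\eqref{eq:weights} gives
\begin{equation*}
u(\tfrac\pi3)=\kappa,\qquad u(\tfrac{2\pi}3)=v(\tfrac\pi3)=w(\tfrac\pi3)=\kappa^2,\qquad w(\tfrac{2\pi}3)=0.
\end{equation*}

\begin{corollary}\label{cor:gap}
Let $0<\eta\leq\pi/6$. Suppose that every rhombus of an admissible tiling is degenerate or has its angles in $[\pi/3+\eta,2\pi/3-\eta]$. Then $c_n(a)\leq\exp(C\sqrt n\log(1/\eta))$, with an absolute constant $C$.
\end{corollary}
\begin{proof}
Split each degenerate rhombus into two triangles. The new tiling is $\eta$-regular by Remark~\ref{rmk:regular}. Walks of length $n$ and nonzero weight map injectively to walks of the same weight on the new tiling, with lengths between $n$ and $2n$. Sum the bound of Theorem~\ref{thm:regular} over these lengths.
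\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nolog}]
The first claim follows from Remark~\ref{rmk:regular} and Theorem~\ref{thm:regular}. The second follows from Corollary~\ref{cor:gap}.
\end{proof}

It remains to deal with rhombi that are arbitrarily close to being degenerate. We view the arguments of the edges as a configuration of points on the circle $\R/\frac\pi3\Z$, so that a rhombus degenerates when its two points collide. (Collisions of this kind were studied for critical dimer weights in~\cite{Gal21}.) We will slightly separate the points that a walk of length $n$ can see, and make each of the other points collide with one of them.

\begin{lemma}\label{lem:deform}
Let $\Til$ be an admissible tiling, and let $f:\R\to\R$ be nondecreasing with $f(x+\pi/3)=f(x)+\pi/3$. There is an admissible tiling $\Til_f$, combinatorially isomorphic to $\Til$, in which a corner of $\Til$ between edges of arguments $x$ and $x+\theta$ has angle $f(x+\theta)-f(x)$.
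\end{lemma}
\begin{proof}
The new angles belong to $[\pi/3,2\pi/3]$. They equal $\pi/3$ in each triangle and have the form $\theta',\pi-\theta',\theta',\pi-\theta'$ in each rhombus. They sum to $2\pi$ around each vertex. Gluing unit-sided tiles with these angles therefore gives a flat surface. The map from the plane to this surface which is affine on each tile of $\Til$ is a bi-Lipschitz homeomorphism. So the surface is complete and simply connected, and hence isometric to the Euclidean plane.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is Theorem~\ref{thm:lower}. For the upper bound, fix $a$ and $n$. Call a tile \emph{relevant} if it lies within distance $n$ of the midpoint of $a$. Every walk counted by $c_n(a)$ has its steps in relevant tiles. The arguments of the edges of the relevant tiles occupy $K=O(n^2)$ classes modulo $\pi/3$. List the real numbers in these classes as an increasing sequence $(x_j)_{j\in\Z}$, so that $x_{j+K}=x_j+\pi/3$. Put $\varepsilon:=1/(2n)$ and define
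\begin{equation*}
f(x):=(1-\varepsilon)x_j+\varepsilon\,\frac{j\pi}{3K}\qquad\text{for }x_j\leq x<x_{j+1}.
\end{equation*}
This function satisfies the assumptions of Lemma~\ref{lem:deform}. Its set of values is invariant under translation by $\pi/3$, and distinct values differ by at least $\eta:=\varepsilon\pi/(3K)$. Thus $\Til_f$ satisfies the assumption of Corollary~\ref{cor:gap}, with $1/\eta=O(n^3)$.

We now compare the weights on $\Til$ and $\Til_f$. An angle $\theta$ of a relevant rhombus is replaced with $\theta'=(1-\varepsilon)\theta+\varepsilon\theta''$ for some $\theta''\in[\pi/3,2\pi/3]$. Hence
\begin{equation*}
|\theta'-\theta|\leq\tfrac\pi3\varepsilon\qquad\text{and}\qquad \tfrac{2\pi}3-\theta'\geq(1-\varepsilon)(\tfrac{2\pi}3-\theta).
\end{equation*}
By~\eqref{eq:weights}, the functions $u(\theta)$, $v(\theta)$, and $w(\theta)/(\frac{2\pi}3-\theta)$ extend to smooth positive functions on $[\pi/3,2\pi/3]$. So there is an absolute constant $C_0$ such that every weight of a relevant tile in $\Til$ is at most $e^{C_0\varepsilon}$ times the corresponding weight in $\Til_f$. A walk of length $n$ uses at most $n$ tiles. Therefore $c_n(a)$ is at most $e^{C_0/2}$ times the same quantity for $\Til_f$, and Corollary~\ref{cor:gap} completes the proof.
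\end{proof}

\begin{thebibliography}{DGHM20}

\bibitem[CS12]{CS12}
D.~Chelkak and S.~Smirnov. Universality in the 2D Ising model and conformal invariance of fermionic observables. \emph{Invent. Math.}, 189:515--580, 2012.

\bibitem[DC12]{DC12}
H.~Duminil-Copin. Divergence of the correlation length for critical planar FK percolation with $1\le q\le4$ via parafermionic observables. \emph{J. Phys. A}, 45:494013, 2012.

\bibitem[DGHM20]{DGHM20}
H.~Duminil-Copin, S.~Ganguly, A.~Hammond, and I.~Manolescu. Bounding the number of self-avoiding walks: Hammersley--Welsh with polygon insertion. \emph{Ann. Probab.}, 48, 2020. arXiv:1809.00760.

\bibitem[DLM18]{DLM18}
H.~Duminil-Copin, J.-H.~Li, and I.~Manolescu. Universality for the random-cluster model on isoradial graphs. \emph{Electron. J. Probab.}, 23, 2018.

\bibitem[DS12]{DS12}
H.~Duminil-Copin and S.~Smirnov. The connective constant of the honeycomb lattice equals $\sqrt{2+\sqrt2}$. \emph{Ann. of Math. (2)}, 175:1653--1665, 2012.

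\bibitem[EGGL12]{EGGL12}
A.~Elvey Price, J.~de Gier, A.~J.~Guttmann, and A.~Lee. Off-critical parafermions and the winding angle distribution of the $O(n)$ model. \emph{J. Phys. A}, 45:275002, 2012.

\bibitem[Gal21]{Gal21}
P.~Galashin. Totally nonnegative critical varieties. arXiv:2110.08548, 2021.

\bibitem[Gla15]{Gla15}
A.~Glazman. Connective constant for a weighted self-avoiding walk on $\Z^2$. \emph{Electron. Commun. Probab.}, 20, paper no.~86, 2015.

\bibitem[GM20]{GM20}
A.~Glazman and I.~Manolescu. Self-avoiding walk on $\Z^2$ with Yang--Baxter weights: universality of critical fugacity and 2-point function. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 56, 2020. arXiv:1708.00395.

\bibitem[GrM14]{GrM14}
G.~R.~Grimmett and I.~Manolescu. Bond percolation on isoradial graphs: criticality and universality. \emph{Probab. Theory Related Fields}, 159:273--327, 2014.

\bibitem[HW62]{HW62}
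J.~M.~Hammersley and D.~J.~A.~Welsh. Further results on the rate of convergence to the connective constant of the hypercubical lattice. \emph{Quart. J. Math. Oxford Ser. (2)}, 13:108--110, 1962.

\bibitem[IC09]{IC09}
Y.~Ikhlef and J.~Cardy. Discretely holomorphic parafermions and integrable loop models. \emph{J. Phys. A}, 42:102001, 2009.

\bibitem[KS05]{KS05}
R.~Kenyon and J.-M.~Schlenker. Rhombic embeddings of planar quad-graphs. \emph{Trans. Amer. Math. Soc.}, 357:3443--3458, 2005.

\bibitem[Nie82]{Nie82}
B.~Nienhuis. Exact critical point and critical exponents of $O(n)$ models in two dimensions. \emph{Phys. Rev. Lett.}, 49:1062--1065, 1982.

\bibitem[Nie90]{Nie90}
B.~Nienhuis. Critical and multicritical $O(n)$ models. \emph{Phys. A}, 163:152--157, 1990.

\bibitem[OAI26]{OAI26}
OpenAI. Mass and covering exponents for fixed-length honeycomb walks. Preprint, \url{https://github.com/openai/math}, 2026.

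\end{thebibliography}

\end{document}
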